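\documentclass{amsart}

\usepackage{amsthm,amssymb}

\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}

\def\ni{\noindent}
\def\ms{\medskip}
\def\Pone{\#\mathrm{P}_1}
\def\la{\langle}
\def\ra{\rangle}
\def\cR{\mathcal{R}}

\title{On the complexity of counting unlabelled graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Burnside's lemma expresses the number $u_n$ of unlabelled graphs on $n$ vertices as a sum over the partitions of $n$. The analogous sum for tanglegrams can be evaluated in time polynomial in $n$, by work of Billey, Konvalinka and Matsen, and of Fusy. Wilf conjectured in 1982 that this is impossible for $u_n$. We prove that computing $u_n$ is complete for Valiant's class $\Pone$ of counting problems with unary input. Wilf's conjecture is therefore equivalent to the assertion that some function in $\Pone$ cannot be computed in polynomial time, and it holds unless $\mathrm{EXP}=\mathrm{NEXP}$. The same hardness holds for unlabelled connected graphs, digraphs, tournaments and binary relations.
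\end{abstract}

\maketitle

\section{Introduction}
Let $u_n$ be the number of \emph{unlabelled graphs} on $n$ vertices, that is, the number of orbits of $\mathfrak{S}_n$ on the simple graphs with vertex-set $\{1,\ldots,n\}$. We view an integer partition $\lambda$ as a multiset of positive integers, with sum $|\lambda|$ and with $\ell(\lambda)$ parts. If $\lambda$ has $m_a$ parts equal to $a$, we set $z_\lambda=\prod_a a^{m_a}m_a!$. A permutation of cycle-type $\lambda$ has
$$
c(\lambda)=\sum_{i<j}\gcd(\lambda_i,\lambda_j)+\sum_i\lfloor\lambda_i/2\rfloor
$$
cycles on unordered pairs. Burnside's lemma then gives the classical formula of Redfield and P\'olya (see~\cite{HP}):
\begin{equation}\label{eq:un}
u_n=\sum_{\lambda\vdash n}w(\lambda),\qquad\text{where } w(\lambda)=\frac{2^{c(\lambda)}}{z_\lambda}.
\end{equation}

This sum has $e^{\Theta(\sqrt n)}$ terms, whereas $u_n$ has only $O(n^2)$ bits. The number of terms is not in itself an obstacle. For tanglegrams and tangled chains, the corresponding sum also has superpolynomially many terms. Yet the product formula of Billey, Konvalinka and Matsen~\cite{BKM} for the number of phylogenetic trees fixed by a permutation, proved bijectively by Fusy~\cite{Fusy}, turns it into a recurrence that runs in polynomial time~\cite{BKM,Fusy}. Wilf~\cite{Wilf} asked whether $u_n$ can be computed in time polynomial in $n$, and conjectured that it cannot (see also Pak's survey~\cite{Pak}).

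The complexity class suited to this question is Valiant's $\Pone$~\cite{Val}. A function $\varphi$ is in $\Pone$ if $\varphi(n)$ is the number of accepting computations, on the input $1^n$, of some nondeterministic polynomial-time Turing machine. Examples are the numbers of Latin squares of order $n$, of partial orders on $\{1,\ldots,n\}$, and of self-avoiding walks of length $n$ in $\mathbb{Z}^2$. Our main result is that each of these sequences, and every other one in $\Pone$, can be read off from the sequence $(u_n)$.

\begin{theo}\label{theo:m}
The following hold.
\begin{itemize}
\item
For every $\varphi\in\Pone$ there is a polynomial $p$, and an algorithm that computes $\varphi(n)$ from $n$ and $u_1,\ldots,u_{p(n)}$ in time polynomial in $n$.
\item
The function $n!\,u_n$ is $\Pone$-complete under polynomial-time Turing reductions. In particular, $u_n$ can be computed in time polynomial in $n$ if and only if every function in $\Pone$ can.
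\end{itemize}
\end{theo}

The second item follows from the first, since $n!\,u_n$ counts the pairs made of a permutation and a graph fixed by it, and so belongs to $\Pone$.

If Wilf's conjecture fails, then by Theorem~\ref{theo:m} every unary language in NP is in P. This implies $\mathrm{E}=\mathrm{NE}$~\cite{Book}, hence $\mathrm{EXP}=\mathrm{NEXP}$ by padding. We do not prove the conjecture unconditionally, and such a proof would separate $\#\mathrm{P}$ from polynomial time. Theorem~\ref{theo:m} also shows that if some function in $\Pone$ needs time $2^{n^{\Omega(1)}}$, then so does $u_n$.

Complete problems for $\Pone$ were given by Valiant~\cite{Val}, by Bertoni, Goldwurm and Sabadini~\cite{BGS} (words of a context-free language), and by Beame et al.~\cite{BVGS} (models of a three-variable sentence). In these examples the structures being counted are designed to simulate a machine. Goldberg~\cite{Gol} proved hardness results for Burnside sums in which the group is part of the input. We know of no earlier completeness result for a fixed classical sequence such as $(u_n)$.

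In~\eqref{eq:un} nothing can be designed, so the machine has to be found among the cycle-types. We first show that the digits of $u_L$, for large $L$, determine sums over tuples of partitions with prescribed gcd statistics. We then show that such statistics can force the parts to be primes and products of two primes, arranged as the tableau of a computation. We borrow three standard tools: the asymptotic expansion of $u_n$ (Oberschelp~\cite{Ob}, Wright~\cite{Wr}), interpolation and digit extraction in counting reductions~\cite{Val}, and the encoding of computations by tiles~\cite{vEB}.

\section{Proof of Theorem~\ref{theo:m}}
We write $\lambda\cup\mu$ for the union of multisets, $(k^f)$ for the partition with $f$ parts equal to $k$, and $o(\lambda)$ for the number of odd parts of $\lambda$. Partitions may be empty. Define
$$
\la\lambda,\mu\ra=\sum_{i,j}\gcd(\lambda_i,\mu_j),
$$
so that $2c(\lambda)=\la\lambda,\lambda\ra-o(\lambda)$. We use three elementary facts. First, $z_\lambda$ divides $|\lambda|!$, and $\sum_{\lambda\vdash n}1/z_\lambda=1$. Second, if $\lambda$ and $\mu$ have no part in common, then
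\begin{equation}\label{eq:union}
w(\lambda\cup\mu)=2^{\la\lambda,\mu\ra}\,w(\lambda)\,w(\mu).
\end{equation}
Third, since $\gcd(a,b)\leq\min(a,b)$,
\begin{equation}\label{eq:min}
\la\lambda,\lambda\ra\leq\ell(\lambda)|\lambda|-\frac12\sum_{i,j}|\lambda_i-\lambda_j|.
\end{equation}
An algorithm computes \emph{from $u$} if it may ask for any value $u_L$, at the cost of $L$ steps. Rational numbers are handled exactly.

\subsection{Prescribing the number of parts and one gcd-sum}\label{sec:one}
For $k\geq1$, let $W_k(s,j,\gamma)$ be the sum of $w(\mu)$ over the partitions $\mu$ that have no part equal to $k$ and satisfy
$$
|\mu|=s,\qquad \ell(\mu)=j,\qquad \la(k),\mu\ra=\gamma.
$$
It vanishes unless $j\leq s$ and $\gamma\leq kj$, which we assume.

\begin{lem}\label{lem:W}
The number $W_k(s,j,\gamma)$ can be computed from $u$ in time polynomial in $k+s$.
\end{lem}

\begin{proof}
Take $m\geq\max(k,s)$, and larger than a suitable absolute constant. Set
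$$
J=m^3,\qquad M=(2m^4)!\,2^{2m^7}.
$$
Throughout, $L$ ranges over the $J+1$ integers $m^8,\ldots,m^8+J$, and we write $(L)_i=L(L-1)\cdots(L-i+1)$. We give two preliminary observations, then treat $k=1$, and then general $k$.

\ms

\ni{\bf Reading digits.} Suppose that we know numbers $F(L)$ of the form
\begin{equation}\label{eq:F}
F(L)=\sum_{\delta\geq0}\sum_{i=0}^J x_{\delta,i}\,(L)_i\,2^{-\delta L}+\varepsilon_L,\qquad 0\leq\varepsilon_L\leq2^{-(m^2+1)L},
\end{equation}
where the $x_{\delta,i}$ are nonnegative integer multiples of $1/M$, do not depend on $L$, and have sum $2^{O(m^7)}$. Then for each $D\leq m^2$ we can find all the $x_{D,i}$ in time polynomial in $m$.

Indeed, $M$ and $(L)_i$ are $2^{O(m^7)}$, so
$$
M\Big(1+\sum_{\delta,i}x_{\delta,i}(L)_i\Big)<2^L.
$$
Multiply~\eqref{eq:F} by $M2^{DL}$. The terms with $\delta<D$ become multiples of $2^L$. Those with $\delta=D$ add up to an integer smaller than $2^L$. The remaining ones, together with the error, add up to less than $1$. Hence
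$$
\big\lfloor M2^{DL}F(L)\big\rfloor\bmod 2^L=M\sum_{i=0}^Jx_{D,i}\,(L)_i.
$$
We thus know $J+1$ values of a polynomial of degree at most $J$, and we interpolate.

\ms

\ni{\bf Bounding the error.} Let $\Lambda$ be a set of partitions of a common integer, all satisfying
\begin{equation}\label{eq:far}
\la\lambda,\lambda\ra\leq kL^2+Lm^2-Lm^3/4.
\end{equation}
We have $w((k^L))\geq2^{(kL^2-L)/2}(kL)^{-L}$ and $\sum_{\lambda\in\Lambda}1/z_\lambda\leq1$. Therefore, for $m$ large enough,
\begin{equation}\label{eq:tail}
\sum_{\lambda\in\Lambda}\frac{w(\lambda)}{w((k^L))}\leq2^{-L\left(m^3/8-m^2/2-1/2-\log_2(kL)\right)}\leq2^{-(m^2+1)L}.
\end{equation}

\ms

\ni{\bf Case $k=1$.} Here we may assume $\gamma=j$. Take $F(L)=u_L/w((1^L))$. Every $\lambda\vdash L$ is uniquely $(1^{L-i})\cup\mu$, where $\mu\vdash i$ has no part equal to $1$. With $\delta=i-\ell(\mu)$, equation~\eqref{eq:union} gives
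$$
\frac{w(\lambda)}{w((1^L))}=(L)_i\,2^{-\delta L}\cdot2^{\binom{i+1}{2}-i(i-\delta)}\,w(\mu).
$$
If $i>J$, then $\ell(\lambda)\leq L-i/2$, so~\eqref{eq:min} implies~\eqref{eq:far}. By~\eqref{eq:tail}, the expansion~\eqref{eq:F} holds with
$$
x_{\delta,i}=2^{\binom{i+1}{2}-i(i-\delta)}\,W_1(i,i-\delta,i-\delta).
$$
For $i\leq J$ we have $c(\mu)\leq m^6$, and $z_\mu$ divides $J!$, so these numbers meet the requirements on size and denominators. Taking $D=s-j$ and $i=s$ yields $W_1(s,j,j)$.

Let $V(s,j)$ be the sum of $w(\lambda)$ over all partitions of $s$ with $j$ parts. By~\eqref{eq:union},
$$
V(s,j)=\sum_{f=0}^{j}2^{f(j-f)}\,w((1^f))\,W_1(s-f,j-f,j-f).
$$
So $V(s,j)$ can also be computed from $u$ in time polynomial in $s$.

\ms

\ni{\bf The general case.} Let $e=s-kj$, so that $|e|\leq m^2$, and take
$$
F(L)=V(kL+e,L)/w((k^L)).
$$
A partition $\lambda$ of $kL+e$ with $L$ parts is uniquely $(k^{L-i})\cup\mu$, where $\mu\vdash ki+e$ has $i$ parts, none equal to $k$. Let $g=\la(k),\mu\ra$ and $\delta=ki-g\geq0$. From~\eqref{eq:union} and $c((k^f))=k\binom f2+f\lfloor k/2\rfloor$ we get
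$$
\frac{w(\lambda)}{w((k^L))}=(L)_i\,2^{-\delta L}\cdot k^i\,2^{k\binom{i+1}{2}-i\lfloor k/2\rfloor-ig}\,w(\mu).
$$
Each of the $i$ parts $a\neq k$ of $\lambda$ satisfies
$$
\sum_{b\in\lambda}|a-b|\geq|L(a-k)-e|\geq L/2.
$$
By~\eqref{eq:min} it follows that $\la\lambda,\lambda\ra\leq kL^2+Le-iL/4$, so~\eqref{eq:far} holds when $i>J$. Hence~\eqref{eq:F} holds with
$$
x_{\delta,i}=k^i\,2^{k\binom{i+1}{2}-i\lfloor k/2\rfloor-ig}\,W_k(ki+e,i,g),\qquad g=ki-\delta.
$$
For $i\leq J$ we have $|\mu|\leq2m^4$, $c(\mu)\leq2m^7$ and $i\lfloor k/2\rfloor+ig\leq2m^7$. So the $x_{\delta,i}$ are multiples of $1/M$, with sum $2^{O(m^7)}$. Taking $D=kj-\gamma$ and $i=j$ yields $W_k(s,j,\gamma)$.
\end{proof}

\subsection{From one partition to a tuple of partitions}\label{sec:tuple}
Fix $h\geq3$. The \emph{profile} of an $h$-tuple $(\mu^1,\ldots,\mu^h)$ of partitions is the list of the numbers
$$
\ell_a=\ell(\mu^a),\qquad s_a=|\mu^a|,\qquad g_{ab}=\la\mu^a,\mu^b\ra\qquad(1\leq a\leq b\leq h).
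$$
Its \emph{size} is $S=\sum_as_a$. We call profile any such list of nonnegative integers with $\ell_a\leq s_a$ and $g_{ab}\leq S^2$, whether or not it comes from a tuple. There are polynomially many profiles of size at most $S$. Let $Z(\pi)$ be the sum of $\prod_a1/z_{\mu^a}$ over all tuples with profile $\pi$. Let $Z^*(\pi)$ be the same sum, restricted to the tuples in which no part equals $1$.

\begin{lem}\label{lem:Z}
For fixed $h\geq3$, the number $Z^*(\pi)$ can be computed from $u$ in time polynomial in the size of $\pi$.
\end{lem}

\begin{proof}
We first compute $Z(\pi)$, and may assume $S\geq1$. The idea is to merge the tuple into a single partition, after multiplying each $\mu^a$ by an integer $d_a$ that identifies it.

\ms

\ni{\bf Choosing the multipliers.} Let $\nu=\binom h2+1$, $C=2^hS^2$ and $R=(2C+1)^{2^{\nu+1}}$. We choose $\nu$ distinct primes in $(R,2R]$, denoted $r_0$ and $r_{ab}=r_{ba}$ for $1\leq a<b\leq h$. A \emph{monomial} is the product of a subset of these primes. We require:
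\begin{itemize}
\item[($*$)] no nontrivial combination of distinct monomials, with integer coefficients in $[-C,C]$, is zero.
\end{itemize}
Choose the primes one at a time, preserving ($*$). A new prime $r$ must avoid the equations $\xi r+\eta=0$, where $\xi$ and $\eta$ are such combinations of the earlier monomials and $\xi\neq0$. This excludes at most $(2C+1)^{2^\nu}=\sqrt R$ values, among them the earlier primes. By Chebyshev's estimates, $(R,2R]$ contains more than $\sqrt R$ primes. Since $R$ is polynomial in $S$, exhaustive search succeeds in polynomial time. Now set
$$
k=2r_0\prod_{a<b}r_{ab},\qquad d_a=2r_0\prod_{b\neq a}r_{ab}.
$$
The $d_a$ are distinct proper divisors of $k$, and $d_b\leq2^hd_a$ for all $a,b$.

\ms

\ni{\bf Merging the tuple.} Put
$$
s=\sum_as_ad_a,\qquad j=\sum_a\ell_a,\qquad\gamma=\sum_a\ell_ad_a.
$$
We claim that the partitions $\lambda$ summed in $W_k(s,j,\gamma)$ correspond bijectively to the tuples with $\ell(\mu^a)=\ell_a$ and $|\mu^a|=s_a$ for all $a$, via
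$$
\lambda=d_1\mu^1\cup\cdots\cup d_h\mu^h.
$$
Here $d\mu$ is $\mu$ with every part multiplied by $d$.

Given such a tuple, its parts are smaller than $R$, hence coprime to the chosen primes. So $\gcd(x,k)=d_a$ for every part $x$ of $d_a\mu^a$. It follows that $\lambda$ has the required statistics, has no part equal to $k$, and determines the tuple.

Conversely, let $\lambda$ be summed in $W_k(s,j,\gamma)$. For each part $x$, the number $\gcd(x,k)$ is a monomial or twice a monomial. Apply ($*$) to the equality $\sum_{x\in\lambda}\gcd(x,k)=\sum_a\ell_ad_a$, in which all coefficients lie in $[0,2S]$. It shows that each $\gcd(x,k)$ is of the form $d_a/2$ or $d_a$, and that the respective numbers $n_a'$ and $n_a''$ of such parts satisfy $n_a'+2n_a''=2\ell_a$. As $\sum_a(n_a'+n_a'')=\sum_a\ell_a$, every $n_a'$ is zero. Thus $\lambda=\bigcup_ad_a\mu^a$ with $\ell(\mu^a)=\ell_a$. Next, $|\mu^a|\leq s/d_a\leq2^hS\leq C$, and $\sum_a(|\mu^a|-s_a)\,d_a/2=0$. By ($*$) again, $|\mu^a|=s_a$. This proves the claim.

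\ms

\ni{\bf Separating the gcd-sums.} For $a\neq b$ and positive integers $x,y<R$ we have
$$
\gcd(d_ax,d_by)=2r_0r_{ab}\gcd(x,y).
$$
All parts of $\lambda$ are even, so $c(\lambda)=\frac12\la\lambda,\lambda\ra=r_0Q(\pi')$, where $\pi'$ is the profile of the tuple, with entries $g'_{ab}$, and
$$
Q(\pi')=\sum_a g'_{aa}\prod_{b\neq a}r_{ab}+\sum_{a<b}2g'_{ab}\,r_{ab}.
$$
The monomials in this expression are distinct because $h\geq3$, and the coefficients lie in $[0,2S^2]$. By ($*$), the value $Q(\pi')$ determines all the $g'_{ab}$. Moreover $z_\lambda=\prod_ad_a^{\ell_a}z_{\mu^a}$. We obtain
$$
S!\,\Big(\prod_ad_a^{\ell_a}\Big)\,W_k(s,j,\gamma)=\sum_{\pi'}S!\,Z(\pi')\,2^{r_0Q(\pi')},
$$
where $\pi'$ ranges over the profiles with the same $\ell_a$ and $s_a$ as $\pi$. Each $S!\,Z(\pi')$ is an integer between $0$ and $S!$, and $S!<2^{r_0}$. The right-hand side is therefore an expansion in base $2^{r_0}$. We compute the left-hand side by Lemma~\ref{lem:W}, and read $S!\,Z(\pi)$ as its digit in position $Q(\pi)$.

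\ms

\ni{\bf Removing the parts equal to $1$.} Take a tuple with no part equal to $1$, and add $f_a$ such parts to $\mu^a$ for each $a$. This divides its weight by $\prod_af_a!$. It adds $f_a$ to $\ell_a$ and to $s_a$, and it adds $f_a\ell_b+f_b\ell_a+f_af_b$ to $g_{ab}$. The new profile thus depends only on the old profile and on the $f_a$. Hence $Z(\pi)-Z^*(\pi)$ is an explicit linear combination of polynomially many values of $Z^*$ at profiles of smaller size. We compute all values of $Z^*$ by increasing size.
\end{proof}

\subsection{Properties that are visible in a profile}
The profile of a tuple determines $\ell(\mu)$, $|\mu|$ and $\la\mu,\mu'\ra$ whenever $\mu$ and $\mu'$ are unions of components of the tuple. These numbers carry more information than it may seem.

We say that $\mu$ and $\mu'$ are \emph{coprime} if every part of $\mu$ is coprime to every part of $\mu'$. For a set $P$ of primes $p_1<\cdots<p_{2m}$, the \emph{nested pairing} of $P$ is the partition
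$$
\widehat P=\{p_ip_{2m+1-i}:\ 1\leq i\leq m\}.
$$

\begin{lem}\label{lem:tests}
Let $\mu$ and $\mu'$ be partitions with no part equal to $1$.
\begin{enumerate}
\item[(i)] They are coprime if and only if $\la\mu,\mu'\ra=\ell(\mu)\ell(\mu')$. The parts of $\mu$ are pairwise coprime if and only if $\la\mu,\mu\ra=|\mu|+\ell(\mu)(\ell(\mu)-1)$.
\item[(ii)] The partition $\mu$ is the set of the first $j$ primes if and only if it has $j$ pairwise coprime parts and $|\mu|$ is the sum of the first $j$ primes.
\item[(iii)] Let $P$ be as above, with $p_1^3>mp_{2m}^2$. Then $\mu=\widehat P$ if and only if $\mu$ has $m$ pairwise coprime parts, $|\mu|=|\widehat P|$, and $\la\mu,P\ra=2m^2+\sum_i(p_i-1)$.
\end{enumerate}
\end{lem}

\begin{proof}
Item (i) is immediate, as is the necessity of the conditions in (ii) and (iii).

For (ii), the least prime factors of the parts are $j$ distinct primes. So $|\mu|$ is at least the sum of the first $j$ primes, with equality only if the parts are these primes.

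For (iii), let $n_i\leq1$ be the number of parts divisible by $p_i$. Then $\la\mu,P\ra=2m^2+\sum_in_i(p_i-1)$, so every $n_i$ equals $1$. No part is divisible by three primes of $P$, because $|\mu|\leq mp_{2m}^2<p_1^3$. Hence every part is divisible by exactly two of them. This defines a perfect matching of $P$, and $|\mu|$ is at least the sum of the products of the matched pairs.

Suppose that a matching pairs $p_1$ with $x\neq p_{2m}$, and $p_{2m}$ with $y$. Replacing these two pairs by $\{p_1,p_{2m}\}$ and $\{x,y\}$ decreases the sum of products by $(p_{2m}-x)(y-p_1)>0$. By induction on $m$, the nested matching is the unique one with least sum. So $|\mu|=|\widehat P|$ forces $\mu=\widehat P$.
\end{proof}

\subsection{Encoding a computation}
Fix $\varphi\in\Pone$. We write $\varphi(n)$ first as a number of words, then as a number of tuples of partitions.

\ms

\ni{\bf From computations to words.} This step is standard (see~\cite{vEB}). The usual simulations preserve the number of accepting computations, so we may assume that $\varphi$ is defined by a machine of the following kind. It has one tape, with cells $1,2,\ldots$, and its head never falls off the left end. The head starts in state $q_0$ on cell $1$, which holds the blank symbol $\sqcup$, and the input $1^n$ occupies cells $2,\ldots,n+1$. Every transition moves the head. There is a single accepting state $q_+$, with no outgoing transition. Let $t=t(n)$ be a polynomial such that every computation has fewer than $t-n-2$ steps. We may take $t$ larger than any given constant.

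A \emph{tile} is a quadruple (top, bottom, left, right) of labels, where $0$ is a neutral label and $\$$ is a new symbol. The set $\Sigma$ of tiles consists of:
\begin{itemize}
\item the \emph{marker} $(\$,\$,0,0)$;
\item for each tape symbol $\sigma$, the \emph{copying tile} $(\sigma,\sigma,0,0)$ and the \emph{accepting tile} $((q_+,\sigma),(q_+,\sigma),0,0)$;
\item for each transition from $(q,\sigma)$ to $(q',\sigma')$, the \emph{transition tile}
$$
((q,\sigma),\sigma',0,\overrightarrow{q'})\quad\text{or}\quad((q,\sigma),\sigma',\overleftarrow{q'},0),
$$
according as the head moves to the right or to the left;
\item for each state $q$ and tape symbol $\sigma$, the two \emph{receiving tiles}
$$
(\sigma,(q,\sigma),\overrightarrow q,0)\quad\text{and}\quad(\sigma,(q,\sigma),0,\overleftarrow q).
$$
\end{itemize}
Let $\cR_1$ be the set of pairs of tiles $(x,y)$ such that the right label of $x$ is the left label of $y$. Let $\cR_t$ be the set of pairs such that the bottom label of $x$ is the top label of $y$. Let $\cR_0$ be the equality relation on $\Sigma$. None of these sets depends on $n$.

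Put $N=t^2+1$. A word $x_1\cdots x_N$ on $\Sigma$ is \emph{valid} if $(x_i,x_{i+d})\in\cR_d$ for $d\in\{1,t\}$ and all $i\leq N-d$, and if the top labels of $x_1,\ldots,x_t$ are
\begin{equation}\label{eq:init}
\$,\ (q_0,\sqcup),\ \underbrace{1,\ldots,1}_{n},\ \sqcup,\ldots,\sqcup.
\end{equation}

In a valid word, the letters $x_1,x_{t+1},x_{2t+1},\ldots,x_N$ are markers, and they delimit $t$ rows. Suppose that the top labels of a row describe a configuration reached by the machine. The tile at the head is then a transition tile or an accepting tile. A non-neutral left or right label is always shared by a transition tile and a receiving tile. So the only receiving tile of the row, if any, is at the new position of the head, and all other tiles are copying tiles.

Each row therefore performs one transition or repeats an accepting configuration, and a computation that halts without accepting cannot be continued. There are more rows than steps. Hence valid words are in bijection with accepting computations, and their number is $\varphi(n)$.

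\ms

\ni{\bf From words to tuples.} Denote the first $2N$ primes larger than $N^2$ by
$$
a_1<a_2<\cdots<a_N<b_N<\cdots<b_2<b_1.
$$
Note the reversed order of the $b_i$. Since $N$ is large, $b_1\leq2N^2$ by Chebyshev's estimates. For $d\in\{0,1,t\}$, let
$$
P_d=\{a_1,\ldots,a_{N-d}\}\cup\{b_{1+d},\ldots,b_N\}.
$$
Its nested pairing joins the positions at distance $d$:
$$
\widehat{P_d}=\{a_ib_{i+d}:\ 1\leq i\leq N-d\}.
$$
Lemma~\ref{lem:tests}(iii) applies to $P_d$, because $a_1^3>N^6>4N^5\geq Nb_1^2$.

Cut the increasing list of all primes up to $b_1$ just before $a_1$, and just after each of
$$
a_1,\ a_2,\ a_{n+2},\ a_t,\ a_{N-t},\ a_{N-1},\ a_N,\ b_{t+1},\ b_2.
$$
This gives eleven intervals $K_0,\ldots,K_{10}$. Each $P_d$ is a union of some of them, and $K_1,\ldots,K_4$ correspond to the four constant stretches of~\eqref{eq:init}.

We consider tuples with no part equal to $1$, whose components are named
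$$
I_j\ \ (0\leq j\leq10),\qquad A_x,\ B_x\ \ (x\in\Sigma),\qquad E_{d,x,y}\ \ \big(d\in\{0,1,t\},\ (x,y)\in\cR_d\big).
$$
The number $h$ of components depends only on the machine. Such a tuple is \emph{good} if the following conditions hold.
\begin{enumerate}
\item For each $j$, we have $I_0\cup\cdots\cup I_j=K_0\cup\cdots\cup K_j$.
\item The union of $I_0$ and all the $A_x$ is the set of primes up to $a_N$. Adding all the $B_x$ gives the set of primes up to $b_1$.
\item For each $d$, the union of the $E_{d,x,y}$ is $\widehat{P_d}$.
\item Each $E_{d,x,y}$ is coprime to $A_{x'}$ for all $x'\neq x$, and to $B_{y'}$ for all $y'\neq y$.
\item For $1\leq j\leq4$, the component $A_x$ is coprime to $I_j$ unless the top label of $x$ is the one that~\eqref{eq:init} prescribes on the $j$th stretch.
\end{enumerate}

Goodness depends only on the profile, and can be decided from the profile in polynomial time. Indeed, (1) and (2) are tested by Lemma~\ref{lem:tests}(ii). Once (1) holds we have $I_j=K_j$, so each $P_d$ is a union of components, and (3) is tested by Lemma~\ref{lem:tests}(iii). Conditions (4) and (5) are tested by Lemma~\ref{lem:tests}(i). Call a profile \emph{good} if it passes these tests.

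Good tuples are in bijection with valid words. By (1) and (2), a good tuple defines two words $x_1\cdots x_N$ and $y_1\cdots y_N$ by the rules $a_i\in A_{x_i}$ and $b_i\in B_{y_i}$. By (3) and (4), the number $a_ib_{i+d}$ is a part of $E_{d,x_i,y_{i+d}}$. In particular this component exists, that is, $(x_i,y_{i+d})\in\cR_d$. The case $d=0$ shows that the two words are equal. The cases $d=1$ and $d=t$, together with (5), show that this word is valid. Conversely, the same rules turn each valid word into a good tuple, and the two maps are inverse to each other.

The union of all components is the same multiset for every good tuple. It consists of the primes up to $b_1$, a second copy of each $a_i$ and each $b_i$, and the three nested pairings. Let $S$ be the sum and $\Pi$ the product of this multiset. Both can be computed in polynomial time, and $S$ is polynomial in $n$. Each component $\mu$ of a good tuple has distinct parts, so $z_\mu$ is the product of its parts. Every good tuple therefore has weight $1/\Pi$, and
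$$
\varphi(n)=\Pi\sum_{\pi}Z^*(\pi),
$$
where $\pi$ ranges over the good profiles of size $S$. There are polynomially many of them, and Lemma~\ref{lem:Z} computes each term from $u$ in polynomial time. This completes the proof of Theorem~\ref{theo:m}.\qed

\section{Application to other families and to random generation}\label{sec:appl}
If $u_n'$ is the number of unlabelled connected graphs on $n$ vertices, then
$$
1+\sum_{n\geq1}u_nx^n=\prod_{n\geq1}(1-x^n)^{-u_n'}.
$$
The first $n$ terms of either sequence give those of the other in polynomial time, so $(u_n')$ is as hard as $(u_n)$. Other classical families are covered by the following extension.

\begin{theo}\label{theo:gen}
Fix an integer $\omega\geq2$ and rational numbers $\alpha>0$ and $\beta\geq0$. With the convention $0^0=1$, let
$$
v_n=\sum_{\lambda\vdash n}\frac{\omega^{c(\lambda)}\,\alpha^{o(\lambda)}\,\beta^{\ell(\lambda)-o(\lambda)}}{z_\lambda}.
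$$
Then the first item of Theorem~\ref{theo:m} holds with $(v_n)$ in place of $(u_n)$.
\end{theo}

By the classical formulas~\cite{HP}, this applies to the numbers of unlabelled structures of the following kinds.
\begin{center}
\begin{tabular}{lc}
family & $(\omega,\alpha,\beta)$\\ \hline
graphs with loops allowed & $(2,2,2)$\\
digraphs & $(4,1,1/2)$\\
binary relations & $(4,2,1)$\\
oriented graphs & $(3,1,1/3)$\\
tournaments & $(2,1,0)$\\
self-complementary graphs on $4n$ vertices & $(16,1,1/4)$
\end{tabular}
\end{center}

\begin{proof}
Let $w(\lambda)$ now denote the summand of $v_n$. Then~\eqref{eq:union} holds with $\omega$ in place of $2$. The weight $w$ is used only in Lemmas~\ref{lem:W} and~\ref{lem:Z}, where we replace the base $2$ by $\omega$.

Suppose first that $\beta>0$. In Lemma~\ref{lem:W}, each $x_{\delta,i}$ gains a factor $\alpha^{-i}$ if $k$ is odd, and $\beta^{-i}$ if $k$ is even. The new denominators are cleared by multiplying $M$ by an integer of size $2^{O(m^4)}$. The partitions in~\eqref{eq:tail} have at most $L$ parts, so the first bound there gains a factor $2^{O(L)}$, which is absorbed by the term $m^3/8$. In Lemma~\ref{lem:Z} all $j$ parts of $\lambda$ are even, so the extra factor is the known number $\beta^j$.

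If $\beta=0$, we restrict everywhere to partitions with odd parts, and use Lemma~\ref{lem:W} only for odd $k$. In Lemma~\ref{lem:Z} we omit the factor $2$ from $k$ and from the $d_a$. The extra factor is now $\alpha^j$, and $2c(\lambda)=r_0Q(\pi')-j$. As $r_0$ is odd, the exponents $c(\lambda)$ of distinct profiles differ by nonzero multiples of $r_0$, and the digits are read as before. In Lemma~\ref{lem:tests}(ii) and in the encoding, the list of all primes is replaced by the list of odd primes.
\end{proof}

Theorem~\ref{theo:m} also bears on random generation. The uniform sampler of Dixon and Wilf~\cite{DW} for unlabelled graphs draws a cycle-type with probability $w(\lambda)/u_n$, and assumes that $u_n$ is known. Wormald~\cite{Wor} removed this assumption by rejection, and obtained expected polynomial time. Unless all of $\Pone$ is computable in polynomial time, unlabelled graphs can thus be sampled efficiently but not counted efficiently.

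Under the same hypothesis they cannot be unranked efficiently. Consider an algorithm that, given $n$ and an integer $i$ in binary, either returns the $i$th unlabelled graph on $n$ vertices in some order, or reports that $i$ is too large. By binary search, $O(n^2)$ calls to it determine $u_n$.

Finally, the proof shows where graphs differ from phylogenetic trees. The hardness comes from the divisibility relations among the cycle lengths, and for binary trees these are totally ordered. To illustrate this, consider the orbits of $\mathfrak{S}_n$ on structures made of $k\geq1$ phylogenetic trees and one graph, all on the same $n$ labels. Their number is $\sum_{\lambda\vdash n} r_\lambda^k\,w(\lambda)$, where $r_\lambda$ is the number of trees fixed by a permutation of cycle-type $\lambda$. Only partitions into powers of $2$ contribute.

Suppose that such a partition $\lambda$ has at least two parts, and that its largest part $a$ has multiplicity $j$. Let $\lambda'$ be $\lambda$ with one part $a$ removed. Then $r_\lambda=(2(n-a)-1)\,r_{\lambda'}$ by~\cite{BKM,Fusy}. Since every part divides $a$, we obtain
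$$
r_\lambda^k\,w(\lambda)=\frac{(2(n-a)-1)^k\;2^{\,n-a+\lfloor a/2\rfloor}}{aj}\;r_{\lambda'}^k\,w(\lambda').
$$
The factor depends only on $(n,a,j)$, and a partition with a single part $a$ contributes $2^{\lfloor a/2\rfloor}/a$. The recurrence of~\cite[Section~3]{Fusy} therefore extends to these structures. Unlabelled graphs become countable in polynomial time as soon as their vertices are the leaves of a phylogenetic tree.

\end{document}
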